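# Smooth solutions of the defocusing cubic half-wave equation on the circle with exponentially growing Sobolev norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equation $i\partial_tu=|D|u+|u|^2u$ on the circle has $C^\infty$ solutions whose $H^s$ norms grow at least exponentially, simultaneously for every $s>1/2$. The initial datum can be a sum of two Fourier modes. Unbounded orbits were previously known only for $s<3/2$, through solutions of limited regularity. The cascade survives small perturbations of the datum within a symmetry class, once one real parameter is readjusted. The same results hold for the dispersion $\sqrt{D^2+M^2}$.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ carry the normalized measure, and let $D=-i\partial_x$. For $M\ge0$ we consider

$$i\partial_tu=\sqrt{D^2+M^2}\,u+|u|^2u,\qquad x\in\mathbb T. \tag{1.1}$$

The case $M=0$ is the defocusing cubic half-wave equation.

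Conservation of mass and energy bounds the $H^{1/2}$ norm. The equation is globally well posed in $H^1$, and smooth data give smooth solutions. For $M=0$ see [GG2, Proposition 1]. For every $M$ this follows from Picard iteration and the Brezis–Gallouët inequality. The question is whether norms above $H^{1/2}$ can be unbounded in time.

### Known results

Gérard and Grellier [GG2] proved amplification of Sobolev norms on long finite time intervals, and raised the problem of unbounded orbits [GG4]. Thirouin [T] proved upper bounds of the form $e^{Ct^2}$. Smooth unbounded orbits are known for related integrable models, namely the cubic Szegő equation [GG4] and its linear perturbation studied by Xu [X1, X2].

The best result for the half-wave equation on the circle is due to Chen [C1]. By integrating backward from $t=+\infty$, he constructed solutions in $\bigcap_{s<3/2}H^s$ whose $H^s$ norms grow exponentially for $1/2<s<3/2$. The restriction is intrinsic to those solutions. He proves that, outside a null set of parameters, they do not belong to $H^{3/2}$ at any time. This leaves open the problem for $s\ge3/2$, and the problem for smooth solutions at any $s>1/2$.

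On the line, Chen [C2] obtained smooth solutions with logarithmic growth along a sequence of times. That construction places packets arbitrarily far apart, which is impossible on the circle. For the cubic Schrödinger equation on $\mathbb T^2$, he obtained for each $s>1$ an unbounded orbit with a datum in $H^s$ chosen according to $s$ [C3].

### New results

Put $\alpha=1+\sqrt{1+M^2}$, so that $\alpha=2$ for the half-wave equation.

**Theorem 1.** *Let $M\ge0$, $\rho>0$ and $0<\delta<1$. For every sufficiently large integer $m$ there are $t_1>0$ and $a>0$, with $|a^2-\alpha|\le2m^{-1/4}$, such that the smooth solution of (1.1) with*

$$u(0,x)=a\,e^{-ix}+\rho\,e^{i(m-1)x}$$

*satisfies*

$$\|u(t)\|_{H^s}\ge\exp\big((1-\delta)(2s-1)\sqrt\alpha\,\rho\,|t|\big)\qquad\text{for all } s>\tfrac12,\ |t|\ge t_1 .$$

This is a special case of a more robust statement. Fix also $p_0\in[0,1)$, and set $\varepsilon=m^{-1/4}$. Let $\mathcal P_m\subset\mathbb R^2\times H^1(\mathbb T)$ be the set of triples $(a,p,w_1)$ with

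$$a>0,\qquad |a^2-\alpha|\le2\varepsilon,\qquad |p|\le p_0,\qquad \|w_1\|_{H^{1/2}}\le\varepsilon^2 .$$

To each triple associate the datum

$$u(0,x)=e^{-ix}w_0(mx),\qquad w_0(y)=a+\rho\,\frac{e^{iy}-p}{1-pe^{iy}}+w_1(y), \tag{1.2}$$

and the rate $\gamma=\rho\sqrt{\alpha(1-p^2)}$.

**Theorem 2.** *Let $m\ge m_0(M,\rho,\delta,p_0)$. Every continuous path in $\mathcal P_m$ from the face $a^2=\alpha-2\varepsilon$ to the face $a^2=\alpha+2\varepsilon$ contains a point whose solution satisfies, for all large $t$,*

$$\sum_{k>\exp(2(1-\delta)\gamma t)}k\,|\hat u(t,k)|^2\ \ge\ (1-\delta)\,m\rho^2 . \tag{1.3}$$

*In particular, at those times $\|u(t)\|_{H^s}\ge e^{(1-\delta)(2s-1)\gamma t}$ for every $s>1/2$.*

The initial kinetic energy $\sum|k||\hat u(0,k)|^2$ is $m\rho^2(1+o(1))$ as $m\to\infty$. So almost all of it escapes to infinite frequency.

**Corollary 3.** *For every $Q_0>0$ there is a real-analytic datum with $\|u(0)\|_{L^2}^2=Q_0$ whose solution grows at least exponentially in every $H^s$, $s>1/2$.*

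*Deduction from Theorem 2.* For Theorem 1, take the path with $p=0$ and $w_1=0$. The datum has real Fourier coefficients, so $u(-t,x)=\overline{u(t,-x)}$, which covers negative times.

For Corollary 3, take $\rho^2=\alpha+Q_0$, $\sqrt\alpha/\rho<p_0<1$, $w_1=0$ and $p=(a^2+\alpha)/(2a\rho)$. This path lies in $\mathcal P_m$ for large $m$. Along it the mass is $a^2-2a\rho p+\rho^2=Q_0$. ∎

To my knowledge, these are the first smooth solutions of (1.1) with unbounded Sobolev norms, and the first unbounded orbits in $H^s$ for $s\ge3/2$. For $M>0$ I know of no earlier unbounded orbit at any regularity. The data are not small, and we do not claim that the cascade is generic.

### Method

The starting point is an idea of Maspero [M, §2] for linear equations. One conjugates by the periodic flow of an operator with constant spectral gaps. This preserves all Sobolev norms and exposes an autonomous Hamiltonian with unbounded orbits. Growth is then read from a chain of commutators that closes after finitely many steps.

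Here the periodic flow is $e^{-itD}$, and the counter-propagating wave $ae^{-ix}$ replaces Maspero's external forcing. As in Chen [C1], on the frequencies $-1+m\mathbb Z$ the conjugated equation is Xu's perturbed Szegő equation, coupled to fast negative modes.

We work forward in time and do not try to approximate the solution in a strong norm. Instead we follow one eigenvector $\psi$ of the Gérard–Grellier Hankel operator, and find a few observables of $\psi$ whose equations close up to errors. The main new point is that these errors are small *relative to the exponentially small observables*, for all time, using only the conservation laws. This rests on a factorization of $\psi$ (Lemma 3) and a transversality estimate (Lemma 5). A shooting argument of Ważewski type then selects the datum.

**Conventions.** Constants in $C$ and $O(\cdot)$ depend only on $M,\rho,\delta,p_0$ and on the exponents of the norms involved. They never depend on $m$, on $t$, or on the point of $\mathcal P_m$. We take $m$ as large as needed. We write $(f|g)=\int f\bar g$ and $\|f\|_\ell=\|f\|_{L^\ell}$, and we fix $r=32/\delta$.

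## 2. The moving frame

Write $u(t,x)=e^{-i(x-t)}w(t,m(x-t))$. Then (1.1) becomes

$$i\partial_tw=\Omega w+|w|^2w,\qquad w(0)=w_0,$$

where $\Omega$ is the Fourier multiplier with symbol $\omega_n=\sqrt{(mn-1)^2+M^2}-(mn-1)$. For $n\ge1$,

$$\omega_0=\alpha,\qquad 0\le\omega_n\le\frac{M^2}{mn},\qquad 0\le\omega_{-n}-2mn\le 2+M. \tag{2.1}$$

Let $z=e^{iy}$. Let $\Pi$ be the projection onto the modes $n\ge0$, and put $L^\ell_+=\Pi L^\ell$. By M. Riesz's theorem, $\Pi$ is bounded on $L^\ell$ for $1<\ell<\infty$. Define

$$v=\Pi w,\qquad q=w-v,\qquad b=\int w,\qquad \phi=\Omega(v-b).$$

When $M=0$ we have $\phi=0$. The equation for $v$ is

$$i\partial_tv=\alpha b+\phi+\Pi(|w|^2w). \tag{2.2}$$

The error terms below will involve the four functions

$$\mathcal M=\{q,\ |q|^2,\ q\bar q^{\,2},\ \bar\phi\}.$$

**Lemma 1.** *For all $t$,*

$$\|w\|_{H^{1/2}}\le C,\qquad \|q\|_{H^{1/2}}\le C\varepsilon^2,\qquad \sum_{n\ge1}n|\hat w(n)|^2=\rho^2+O(\varepsilon^2). \tag{2.3}$$

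*Moreover, every $\mu\in\mathcal M$ satisfies*

$$\|\mu\|_{H^{1/3}}\le C\varepsilon^2,\qquad \|(\partial_t-2m\partial_y)\mu\|_{H^{1/3}}\le C. \tag{2.4}$$

*Proof.* The quantities

$$Q=\|w\|_2^2,\qquad P=\sum_n n|\hat w(n)|^2,\qquad H=(\Omega w|w)+\tfrac12\|w\|_4^4$$

are conserved. We have

$$\frac{z-p}{1-pz}=-p+(1-p^2)\sum_{n\ge1}p^{n-1}z^n. \tag{2.5}$$

Since $m\|w_1\|_{H^{1/2}}^2\le1$, evaluation at $t=0$ gives

$$Q=\alpha-2\sqrt\alpha\,\rho p+\rho^2+O(\varepsilon),\qquad P=\rho^2+O(\varepsilon^2),\qquad H\le C. \tag{2.6}$$

All terms of $H$ are nonnegative, so (2.1) gives $m\|q\|_{H^{1/2}}^2\le C$. Together with the conservation of $P$ and $Q$, this proves (2.3).

The product law $H^s\cdot H^s\subset H^{2s-1/2}$, valid for $0<s<1/2$, shows that boundedness in every $H^s$ with $s<1/2$ is preserved under products. By (2.1),

$$(\partial_t-2m\partial_y)q=-i\nu(D)q-i(1-\Pi)(|w|^2w),$$

where $\nu$ is a uniformly bounded symbol. The right side is therefore bounded in every $H^s$ with $s<1/2$. The Leibniz rule now gives (2.4) for the first three elements of $\mathcal M$.

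Finally, (2.1) and (2.2) give $\|\phi\|_{H^{3/2}}\le C/m$ and $\|\partial_t\phi\|_{H^{1/3}}\le C$. This proves (2.4) for $\bar\phi$. ∎

In particular, $w$, $v$ and $q$ are uniformly bounded in each $L^\ell$ with $\ell<\infty$. We never use a uniform $L^\infty$ bound.

## 3. The top eigenvector of the Hankel operator

The antilinear involution $Jf=\bar z\bar f$ exchanges $L^2_+$ with its orthogonal complement. For a bounded function $F$, define on $L^2_+$

$$T_Ff=\Pi(Ff),\qquad K_Ff=\Pi(F\,Jf),\qquad S^*f=\Pi(\bar zf).$$

The operator $K_F$ is antilinear, has the Hankel matrix $(\hat F(j+k+1))_{j,k\ge0}$, and satisfies $(K_Ff|g)=(K_Fg|f)$. Splitting into nonnegative and negative modes gives

$$F\,Jf=K_Ff+JT_{\bar F}f,\qquad \bar Ff=T_{\bar F}f+JK_Ff,\qquad T_{|F|^2}=K_F^2+T_FT_{\bar F}. \tag{3.1}$$

Put $K=K_w=K_v$ and $L=K^2$. The operator $L$ is linear, self-adjoint and nonnegative, with $(Lf|g)=(Kg|Kf)$. By (2.3),

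$$\operatorname{tr}L=\sum_{n\ge1}n|\hat w(n)|^2=\rho^2+O(\varepsilon^2).$$

Let $\sigma=\sigma(t)$ be its largest eigenvalue. Throughout Sections 3–5 we work on a time interval on which

$$|\sigma-\rho^2|<\varepsilon. \tag{G}$$

Then $\sigma$ is simple, and the other eigenvalues are at most $2\varepsilon$. Let $\psi$ be a unit eigenvector for $\sigma$. Since $K$ commutes with $L$, we have $K\psi=\lambda\psi$ with $|\lambda|^2=\sigma$.

Let $R$ be the reduced resolvent. It equals $(\sigma-L)^{-1}$ on $\psi^\perp$ and vanishes on $\psi$.

We use two classical theorems on Hankel matrices [P, Chapters 1 and 4].

* **Nehari.** An operator on $L^2_+$ of the above type, with a bounded Hankel matrix, equals $K_F$ for some $F$ with $\|F\|_\infty$ equal to its operator norm. Hence its norm on $L^r_+$ is at most $C$ times its norm on $L^2_+$.
* **Adamyan–Arov–Krein.** The distance in operator norm from a compact Hankel operator to the Hankel operators of rank at most one is attained, and equals its second singular value.

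**Lemma 2.** *The operators $K$ and $R$ have norm at most $C$ on $L^r_+$.*

*Proof.* For $K$ this follows from Nehari's theorem.

Choose a Hankel operator $K_1$ of rank at most one with $\|K-K_1\|\le\sqrt{2\varepsilon}$, and put $L_1=K_1^2$. By Nehari's theorem, on $L^r_+$ we have $\|L_1\|\le C$ and $\|L-L_1\|\le C\sqrt\varepsilon$. Also $L_1^2=\sigma_1L_1$ with $\sigma_1=\sigma+O(\sqrt\varepsilon)$. On the circle $|\zeta-\sigma|=\sigma/2$, the operator

$$(\zeta-L_1)^{-1}=\zeta^{-1}\big(1+(\zeta-\sigma_1)^{-1}L_1\big)$$

is therefore uniformly bounded on $L^r_+$. By a Neumann series, so is $(\zeta-L)^{-1}$. The lemma follows from

$$R=\frac1{2\pi i}\oint_{|\zeta-\sigma|=\sigma/2}(\zeta-\sigma)^{-1}(\zeta-L)^{-1}\,d\zeta .\qquad ∎$$

Define

$$X=(v|\psi),\qquad Y=(1|\psi),\qquad \kappa=(S^*\psi|\psi),\qquad d=S^*\psi-\kappa\psi,\qquad h_0=T_{\bar v}\psi .$$

In Xu's integrable model, $|X|^2-\alpha|Y|^2$ is one of the conservation laws [X2].

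**Lemma 3.** *We have $Y\ne0$ and $|\kappa|<1$. The number $c=X/Y$ satisfies*

$$\|v-c\|_2^2=\sigma+O(\varepsilon),\qquad\text{and hence } |c|\le C. \tag{3.2}$$

*Moreover,*

$$\psi=\frac{\tilde\psi}{1-\kappa z},\qquad h_0=\frac{\tilde h_0}{1-\kappa z},\qquad \|d\|_r+\|\tilde\psi\|_r+\|\tilde h_0\|_{16}\le C|Y|, \tag{3.3}$$

*with $\tilde\psi,\tilde h_0\in L^2_+$, and*

$$\|\psi\|_{16}\le C|Y|^{-15/16}. \tag{3.4}$$

*Proof.* Put $g=Yv-X$. Then $g\perp\psi$. Since $JS^*\psi=\bar\psi-Y$,

$$KS^*\psi=\Pi(v\bar\psi)-Yv=X+zK\psi-Yv=zK\psi-g.$$

Apply $K$ and use $K(zf)=S^*Kf$. This gives $(\sigma-L)S^*\psi=Kg$. Hence

$$Kg\perp\psi,\qquad d=RKg.$$

Next, $(zK\psi|v)=(K\psi|K1)=(L1|\psi)=\sigma Y$. Therefore

$$(Kg|RKg)=(Kg|S^*\psi)=(KS^*\psi|g)=\sigma|Y|^2-\|g\|_2^2 .$$

Since $g\perp\psi$, we have $\|Kg\|_2^2\le2\varepsilon\|g\|_2^2$. Thus

$$0\le\sigma|Y|^2-\|g\|_2^2\le C\varepsilon\|g\|_2^2 . \tag{3.5}$$

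The means of $\psi$ and $h_0$ are $\bar Y$ and $\bar X$, and $S^*$ commutes with $T_{\bar v}$. Hence

$$(1-\kappa z)\psi=\bar Y+zd,\qquad (1-\kappa z)h_0=\bar X+zT_{\bar v}d. \tag{3.6}$$

If $Y=0$, then (3.5) gives $g=0$, so $d=0$, and (3.6) gives $\psi=0$. This is impossible, so $Y\neq0$. Dividing (3.5) by $|Y|^2$ proves (3.2).

The identity $1-|Y|^2=\|S^*\psi\|_2^2=|\kappa|^2+\|d\|_2^2$ gives $1-|\kappa|^2\ge|Y|^2>0$. By Lemma 2, $\|d\|_r\le C\|g\|_r\le C|Y|$. Now (3.3) follows from (3.6) and Hölder's inequality, since $r\ge32$.

Finally, $(1-\kappa z)^{-1}$ has $L^2$ norm at most $|Y|^{-1}$ and $L^\infty$ norm at most $2|Y|^{-2}$. Its $L^{32}$ norm is therefore at most $2|Y|^{-31/16}$. Together with (3.3), this proves (3.4). ∎

## 4. An approximate Lax pair

Put $\mathcal T=T_{|w|^2}$. Using (3.1) and $K_{\bar w}=K_{\bar q}$, we compute

$$\begin{aligned}
K_{|w|^2w}f&=\Pi\big(|w|^2(Kf+JT_{\bar w}f)\big)\\
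&=\mathcal TKf+\Pi\big(w\,J(wT_{\bar w}f)\big)\\
&=\mathcal TKf+\Pi\big(w\,J(T_wT_{\bar w}f+JK_{\bar q}T_{\bar w}f)\big)\\
&=\mathcal TKf+K(\mathcal T-L)f+T_wK_{\bar q}T_{\bar w}f .
\end{aligned}$$

For $q=0$ this is the identity behind the Lax pair of Gérard and Grellier [GG1, GG3].

By (2.2), $v$ is $C^1$ in time with values in $H^1$. So $K$ is $C^1$ in operator norm, and

$$\dot K=-i(\mathcal TK+K\mathcal T-K^3+W),\qquad W=T_wK_{\bar q}T_{\bar w}+K_\phi .$$

Since $K$ is antilinear, it follows that

$$i\dot L=[\mathcal T,L]+A,\qquad A=WK-KW.$$

Choose $\psi$ to be $C^1$ in time. Differentiating $L\psi=\sigma\psi$ gives

$$(\sigma-L)(i\dot\psi-\mathcal T\psi)=A\psi-i\dot\sigma\psi .$$

The number $(i\dot\psi-\mathcal T\psi|\psi)$ is real, so we can choose the phase of $\psi$ to make it vanish. Then

$$i\dot\sigma=(A\psi|\psi),\qquad i\dot\psi=\mathcal T\psi+RA\psi. \tag{4.1}$$

To describe $A\psi$, put $h=T_{\bar w}\psi=h_0+\bar q\psi$ and define the linear form

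$$B(f)=(f|W\psi)=\int zq\,h\,T_{\bar w}f+\int z\bar\phi\,\psi f .$$

From $K\psi=\lambda\psi$ and the symmetry of $K$ we get

$$(f|A\psi)=\lambda B(f)-\overline{B(Kf)}. \tag{4.2}$$

**Lemma 4.** $|\dot\kappa|\le C$.

*Proof.* We have $\|h\|_{4/3}\le C\|w\|_4\|\psi\|_2\le C$ and $\|T_{\bar w}f\|_8\le C\|f\|_{16}$. Hölder's inequality gives $|B(f)|\le C\|f\|_{16}$. By (4.1), (4.2) and Lemma 2,

$$|(f|i\dot\psi)|\le\big\||w|^2f\big\|_2+|(Rf|A\psi)|\le C\|f\|_r\qquad (f\in L^r_+).$$

Since $(i\dot\psi|\psi)$ is real,

$$i\dot\kappa=(i\dot\psi|z\psi)-(S^*\psi|i\dot\psi)=\big(i\dot\psi\,\big|\,(z-\bar\kappa)\psi\big)-(d|i\dot\psi).$$

On the circle, $|(z-\bar\kappa)\psi|=|\tilde\psi|$. The claim follows from (3.3) and $|Y|\le1$. ∎

## 5. The relative error estimate

For an integer $N\ge1$, put

$$k_N=\sum_{0\le n<2N}(\kappa z)^n,\qquad \mu_N=\sum_{N-1\le n<2N-1}\hat\mu(-n)\,\bar z^{\,n}.$$

Define

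$$\eta(t)=\sum_{\mu\in\mathcal M}\ \sum_{N=1,2,4,\dots}\|\mu_Nk_N\|_{4/3}.$$

Let $F\in L^4_+$. By considering Fourier supports, we see that

$$\int\frac{\mu F}{1-\kappa z}=\sum_{N=1,2,4,\dots}\int\mu_Nk_NF .$$

The right side has modulus at most $\eta\|F\|_4$. Hence (3.3) yields

$$\Big|\int\mu f\psi\Big|+\Big|\int\mu fh_0\Big|\le C\eta\,|Y|\,\|f\|_8\qquad(\mu\in\mathcal M,\ f\in L^8_+). \tag{5.1}$$

Lemma 1 does not bound $\eta$ at a fixed time. However, $\mu$ travels at speed $2m$, while $k_N$ is concentrated near a point that moves at bounded speed. This makes $\eta$ small on average.

**Lemma 5.** *On every bounded interval $I$ on which (G) holds,*

$$\int_I\eta\,dt\le C\varepsilon^2(1+|I|).$$

*Proof.* It suffices to prove $\int_I\eta\le C\varepsilon^2/m$ when $I=[t',t'']$ has length at most $1/m$.

Let $G_N(\xi)=\min(N,|1-e^{i\xi}|^{-1})$, so that $\|G_N\|_{4/3}\le CN^{1/4}$. We claim that there is a $C^1$ function $y_0$ on $I$, with $|\dot y_0|\le C$, such that

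$$|k_N(t,y)|\le C\,G_N(y-y_0(t)). \tag{5.2}$$

There are two cases.

* If $|\kappa(t')|\le1/2$, then $|\kappa|\le3/4$ on $I$ by Lemma 4. So $|k_N|\le4$, and we take $y_0=0$.
* Otherwise $|\kappa|\ge1/4$ on $I$, and we write $\kappa=|\kappa|e^{-iy_0}$. Lemma 4 bounds $\dot y_0$. Then (5.2) follows from $|k_N|\le\min(2N,2/|1-\kappa z|)$ and $|1-e^{i(y-y_0)}|\le2|1-\kappa z|$.

Put $F_N=(\partial_t-2m\partial_y)\mu_N$. Integrating along characteristics,

$$\mu_N(t,y)=\mu_N\big(t',y+2m(t-t')\big)+\int_{t'}^tF_N\big(\tau,y+2m(t-\tau)\big)\,d\tau .$$

Substitute $y=y_0(t)+\xi$. On $I$, the map $t\mapsto y_0(t)+2mt$ has derivative in $[m,3m]$, and its range has length less than $2\pi$. A change of variables, Minkowski's inequality and (2.4) give, uniformly in $\xi$,

$$\begin{aligned}
\|\mu_N(t,y_0(t)+\xi)\|_{L^{4/3}_t(I)}&\le Cm^{-3/4}\Big(\|\mu_N(t')\|_2+m^{-1}\sup_I\|F_N\|_2\Big)\\
&\le Cm^{-3/4}\varepsilon^2N^{-1/3}.
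\end{aligned}$$

By Hölder's inequality in time, (5.2) and Fubini's theorem,

$$\int_I\|\mu_Nk_N\|_{4/3}\,dt\le Cm^{-1/4}\,\|G_N\|_{4/3}\;m^{-3/4}\varepsilon^2N^{-1/3}\le C\,\frac{\varepsilon^2}{m}\,N^{-1/12}.$$

This is summable over dyadic $N$. ∎

**Lemma 6.** *We have*

$$i\dot X=\alpha bY+O(\eta|Y|),\qquad i\dot Y=-\sigma Y-\bar bX+O(\eta|Y|),\qquad |\dot\sigma|\le C\eta|Y|^{1/16}.$$

*Proof.* Since $T_{\bar w}f=T_{\bar v}f+\bar qf$,

$$B(f)=\int z\Big[q\,h_0T_{\bar v}f+|q|^2\big(h_0f+\psi T_{\bar v}f\big)+q\bar q^{\,2}\psi f+\bar\phi\,\psi f\Big].$$

So (5.1) gives $|B(f)|\le C\eta|Y|\|f\|_{16}$. Taking $f=\psi$ and using (3.4), (4.1) and (4.2), we obtain the bound on $\dot\sigma$. By (4.2) and Lemma 2 we also obtain

$$|(v|RA\psi)|+|(1|RA\psi)|\le C\eta|Y|. \tag{5.3}$$

*The equation for $Y$.* By (4.1), $i\dot Y=-(1|\mathcal T\psi)-(1|RA\psi)$. We have $T_{\bar w}1=\bar b+\bar q$ and $(1|h)=X$. Thus (3.1) gives

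$$(1|\mathcal T\psi)=\sigma Y+(\bar b+\bar q\,|\,h)=\sigma Y+\bar bX+\overline{\int\big(qh_0+|q|^2\psi\big)} .$$

Now apply (5.1) and (5.3).

*The equation for $X$.* By (2.2) and (4.1),

$$i\dot X=(i\dot v|\psi)-(v|i\dot\psi)=\alpha bY+(\phi|\psi)+\big(q\,\big|\,|w|^2\psi\big)-(v|RA\psi).$$

By (3.1), $|w|^2\psi=w(h+JK\psi)=wh+\sigma\psi+\bar\lambda Jh$. Only negative modes pair with $q$, so

$$\big(q\,\big|\,|w|^2\psi\big)=\overline{\int|q|^2h}+\lambda\int zqh .$$

Substitute $h=h_0+\bar q\psi$. Each resulting integral is of the type bounded in (5.1), and so is $(\phi|\psi)=\overline{\int\bar\phi\psi}$. Together with (5.3), this completes the proof. ∎

## 6. The reduced system and the shooting argument

Define two real observables:

$$\theta=|c|^2-\alpha,\qquad \beta=\operatorname{Im}(\bar bc).$$

They do not depend on the phase of $\psi$. Wherever (G) holds, they are bounded and depend continuously on $w$.

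**Initial values.** Suppose first that $w_1=0$. By (2.5), $K(0)$ has the matrix $\rho(1-p^2)p^{j+k}$. Hence $\sigma=\rho^2$, and we may take $\psi=\sqrt{1-p^2}/(1-pz)$. This gives $Y=\sqrt{1-p^2}$ and $X=a\sqrt{1-p^2}$.

In general, $w_1$ changes $K(0)$ by at most $\varepsilon^2$ in norm. So $c(0)=a+O(\varepsilon^2)$ and $b(0)=a-\rho p+O(\varepsilon^2)$, and

$$\sigma(0)=\rho^2+O(\varepsilon^2),\qquad \theta(0)=a^2-\alpha+O(\varepsilon^2),\qquad \beta(0)=O(\varepsilon^2). \tag{6.1}$$

Let $[0,t_*)$ be the maximal interval on which (G) holds and $|\theta|<3\varepsilon$. By (6.1), $0<t_*\le\infty$.

**Lemma 7.** *On $[0,t_*)$,*

$$\dot\theta=2\beta\theta+O(\eta),\qquad \dot\beta=\gamma^2-\beta^2+O(\varepsilon+\eta),\qquad \frac{d}{dt}\log|Y|=-\beta+O(\eta). \tag{6.2}$$

*Proof.* The third equation follows directly from Lemma 6. That lemma also gives

$$i\dot c=\alpha b+\sigma c+\bar bc^2+O(\eta). \tag{6.3}$$

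Thus $\dot\theta=2\operatorname{Im}(\bar c\,i\dot c)=2\beta(|c|^2-\alpha)+O(\eta)$, which is the first equation.

For the second we need an equation for $b$. By (3.1), $T_{|v|^2}1=L1+\bar bv$. So (2.2) and (2.3) give

$$i\dot b=\alpha b+(v|T_{|v|^2}1)+O(\varepsilon^2)=(\alpha+Q)b+(v|L1)+O(\varepsilon^2).$$

We have $L1=\sigma Y\psi+O(\varepsilon)$ in $L^2$. Hence $(v|L1)=\sigma|Y|^2c+O(\varepsilon)$ and

$$\sigma|Y|^2=\|K1\|_2^2+O(\varepsilon)=Q-|b|^2+O(\varepsilon).$$

Therefore

$$i\dot b=(\alpha+Q)b+(Q-|b|^2)c+O(\varepsilon). \tag{6.4}$$

Put $\chi=b\bar c$ and $\Delta=Q+\alpha-\rho^2$. Then $\operatorname{Im}\chi=-\beta$. From (3.2), (G) and $|\theta|<3\varepsilon$ we get

$$\chi+\bar\chi=\Delta+O(\varepsilon),\qquad |\chi|^2=\alpha|b|^2+O(\varepsilon).$$

Combining these with (6.3) and (6.4),

$$\begin{aligned}
i\dot\chi&=\Delta\chi-\chi^2+\alpha Q-2\alpha|b|^2+O(\varepsilon+\eta)\\
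&=\alpha Q-|\chi|^2+O(\varepsilon+\eta)\\
&=\alpha Q-\tfrac14\Delta^2-\beta^2+O(\varepsilon+\eta).
\end{aligned}$$

By (2.6), $\alpha Q-\Delta^2/4=\alpha\rho^2(1-p^2)+O(\varepsilon)=\gamma^2+O(\varepsilon)$. Taking real parts finishes the proof. ∎

**Lemma 8.** *On $[0,t_*)$,*

$$|Y(t)|\le Ce^{-(1-\delta/2)\gamma t},\qquad |\sigma(t)-\rho^2|\le C\varepsilon^2. \tag{6.5}$$

*If $|\theta(t')|>\varepsilon$ for some $t'<t_*$, then $\theta$ keeps its sign on $[t',t_*)$.*

*Proof.* The rate $\gamma$ lies in a fixed compact subset of $(0,\infty)$. Fix $t_0$, independent of $m$ and of the datum, with $\tanh(\gamma t_0)\ge1-\delta/8$.

A solution of $\dot x=\gamma^2-x^2$ with $x(t')\ge0$ stays between $\gamma\tanh(\gamma(t-t'))$ and $\max(x(t'),\gamma)$ for $t\ge t'$. Suppose that $t'=0$ or that $\beta(t')\ge0$. Then (6.1), (6.2), Lemma 5 and Gronwall's inequality give

$$\beta(t)\ge\gamma\tanh\big(\gamma(t-t')\big)-C\varepsilon\qquad\text{for } t'\le t\le t'+2t_0,\ t<t_* .$$

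Apply this successively with $t'=0,t_0,2t_0,\dots$. We obtain $\beta\ge(1-\delta/4)\gamma$ on $[t_0,t_*)$. Since $\beta$ is bounded,

$$\int_{t'}^t\beta\ge(1-\delta/4)\gamma(t-t')-C\qquad(0\le t'\le t<t_*). \tag{6.6}$$

The bound on $Y$ follows from (6.2), (6.6) and Lemma 5.

By Lemma 6, and by Lemma 5 applied on unit intervals,

$$|\sigma(t)-\sigma(0)|\le C\int_0^t\eta(\tau)e^{-\gamma\tau/32}\,d\tau\le C\varepsilon^2 .$$

Together with (6.1), this proves (6.5).

In the same way, the first equation of (6.2) gives

$$\theta(t)\exp\Big(-2\int_{t'}^t\beta\Big)=\theta(t')+O\Big(\int_{t'}^t\eta(\tau)e^{-\gamma(\tau-t')}\,d\tau\Big)=\theta(t')+O(\varepsilon^2).$$

This proves the last assertion. ∎

**Proposition 9.** *Every path as in Theorem 2 contains a point with $t_*=\infty$.*

*Proof.* Parametrize the path by $[0,1]$. Let $U_\pm$ be the set of parameters for which $\pm\theta(t)>\varepsilon$ at some time $t\in[0,t_*)$.

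Both sets are open, because the flow is continuous in $H^1$ and membership is expressed by strict inequalities on a compact time interval. They are disjoint by Lemma 8. By (6.1), one endpoint of the path lies in $U_-$ and the other in $U_+$. Since $[0,1]$ is connected, some parameter lies in neither set. For this parameter, $|\theta|\le\varepsilon$ on $[0,t_*)$.

Suppose that $t_*<\infty$. By (6.5) and the continuity of $\sigma$, condition (G) holds on an interval extending beyond $t_*$. By Lemma 3, $\theta$ is defined and continuous there. So $|\theta|<3\varepsilon$ also holds slightly beyond $t_*$. This contradicts maximality. ∎

## 7. Proof of Theorem 2

Take the solution given by Proposition 9. For it, (6.5) holds for all $t\ge0$.

For an integer $N\ge1$, write $\psi=\psi_{<N}+\psi_{\ge N}$ according to Fourier modes. By (3.3), the functions $\psi$ and $\tilde\psi k_N$ have the same coefficients below $N$. Interpolating between $\|k_N\|_2\le\sqrt{2N}$ and $\|k_N\|_\infty\le2N$, we get

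$$\|\psi_{<N}\|_2\le\|\tilde\psi\|_r\,\|k_N\|_{2r/(r-2)}\le C|Y|\,N^{1/2+1/r}.$$

Choose $N=N(t)=\lceil e^{2(1-\delta)\gamma t}\rceil$. Since $r=32/\delta$, we have $(1-\delta)(1+2/r)<1-\delta/2$. So (6.5) implies $\|\psi_{<N}\|_2\to0$ as $t\to\infty$.

The columns $k\ge N$ of the matrix of $K$ contain only the coefficients $\hat w(n)$ with $n>N$, each at most $n$ times. Bounding this part of $K$ by its Hilbert–Schmidt norm gives

$$\sqrt\sigma=\|K\psi\|_2\le\sqrt\sigma\,\|\psi_{<N}\|_2+\Big(\sum_{n>N}n|\hat w(t,n)|^2\Big)^{1/2}.$$

Consequently,

$$\liminf_{t\to\infty}\ \sum_{n>N(t)}n|\hat w(t,n)|^2\ge\rho^2-C\varepsilon^2 .$$

Finally, $|\hat u(t,mn-1)|=|\hat w(t,n)|$, and $mn-1\ge(m-1)n\ge n$ for $n\ge1$. For large $m$ we have $(m-1)(\rho^2-C\varepsilon^2)>(1-\delta)m\rho^2\ge1$. This proves (1.3).

The Sobolev lower bound follows because $k^{2s}\ge k\,e^{2(1-\delta)(2s-1)\gamma t}$ on the range of summation in (1.3). ∎
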